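\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\tO}{\widetilde{\mathbb{O}}}
\newcommand{\hO}{\widehat{\mathbb{O}}}
\newcommand{\bO}{\overline{\mathbb{O}}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fX}{\mathfrak{X}}
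\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Dim}{Dim}

\title{Unipotent Representations of Complex Groups Come from Rigid Orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every unipotent representation of a complex reductive group can be built from one attached to a rigid nilpotent orbit of a Levi subgroup, using unitary induction, direct summands, and classical complementary series. This was known for linear classical groups. Our argument also covers spin and exceptional groups, and it confirms the conjectural description of the unitary dual due to Davis and Mason-Brown for these representations. The main step extends the maximality theorem for unipotent ideals from the finitely many parameters attached to the covers of an orbit to their entire convex hull. For real groups, we show that the maximality hypothesis can be deleted from the unitarity theorem of Davis and Mason-Brown.
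\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $G$ be a connected complex reductive group with Lie algebra $\fg$. Losev, Mason-Brown and Matvieievskyi \cite{LMBM} attach an ideal $I_0(\tO) \subset U(\fg)$ to every finite connected equivariant cover $\tO$ of a nilpotent co-adjoint orbit. An irreducible Harish-Chandra bimodule annihilated on both sides by one of these ideals is a \emph{unipotent representation} of $G$. The ideals are maximal by \cite{LMBM} and \cite{MBM}, and the representations are unitary by \cite{DM}.

The interest of these representations lies in Vogan's expectation \cite{Vogan1987} that a small number of them should generate the unitary dual. Davis and Mason-Brown have proposed a list of generators.

\begin{conj}[Conj 1.7, \cite{DM}, for complex groups]\label{conj:DM}
Every irreducible unitary representation of $G$ arises from a unipotent representation of a Levi subgroup attached to a birationally rigid orbit, by unitarity-preserving induction, complementary series, and passage to direct summands.
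\end{conj}

Covers do not appear in this list. The conjecture therefore predicts that the representations attached to covers are redundant. This is not visible geometrically: many covers, listed for exceptional groups in \cite[Sec 3.9]{MBM}, are birationally rigid although the orbits below them are induced.

Our main result verifies the prediction. It needs only rigid orbits, and only complementary series of the classical kind (\cite{DM} allows a more general kind). Call a representation \emph{essentially unipotent} if it is unipotent up to a unitary central twist, see Definition \ref{def:essential}.

\begin{theorem}[See Theorem \ref{thm:step} and Corollary \ref{cor:rigid} below]\label{thm:introrigid}
Let $\cB$ be a unipotent representation of $G$ attached to a cover of an orbit which is not rigid. There is a proper Levi subgroup $L$ and an essentially unipotent representation $\cB_L$ of $L$ such that one of the following holds:
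\begin{itemize}
\item[(a)] $\cB$ is a direct summand of $\Ind_L^G \cB_L$.
\item[(b)] For some positive character $\chi$ of $L$, the representations $\Ind_L^G(\cB_L \otimes \chi^t)$, $0 \leq t \leq 1$, are irreducible and unitary, and the one at $t=1$ is $\cB$.
\end{itemize}
Finitely many such steps lead from a rigid orbit to any unipotent representation.
\end{theorem}

For linear classical groups, a statement of this kind is proved case by case in \cite[Chp 10]{LMBM}, building on \cite{Barbasch}. As far as we know, the result is new for spin and exceptional groups. The proof uses the classification of orbits at one point, Lemma \ref{lem:scalar}, and it needs no tables of infinitesimal characters beyond those behind the results we cite.

The irreducibility in (b) comes from a convexity theorem. The quantizations $\cA_\lambda(\OO)$ of an orbit $\OO$ depend on a parameter $\lambda$ in a vector space. Write $I_\lambda(\OO)$ for the kernel of $U(\fg) \to \cA_\lambda(\OO)$. Each unipotent ideal attached to a cover of $\OO$ is of this form, for a real $\lambda$.

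\begin{theorem}[See Theorem \ref{thm:convex} below]\label{thm:introconvex}
Let $G$ be semisimple. Suppose $\operatorname{Re}\lambda$ lies in the convex hull of the parameters of the unipotent ideals attached to the covers of $\OO$. Then $I_\lambda(\OO)$ is a maximal ideal and $\cA_\lambda(\OO)$ is a simple algebra.
\end{theorem}

The proof takes as input the maximality theorem of \cite{MBM} and the weak unipotence theorem of Ma and Yu \cite{MY}. It combines two classical devices: the Casimir inequality in the work of Vogan \cite[Sec 8]{Vogan1984} and Wallach \cite{Wallach}, and the factorization of a Shapovalov determinant as in \cite{KK}.

In Section \ref{sec:real} we turn to real groups. The unitarity theorem \cite[Thm 1.5]{DM} assumes that the annihilator is both maximal and very weakly unipotent. The first assumption turns out to be unnecessary.

\begin{theorem}[See Theorem \ref{thm:real} below]
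An irreducible Hermitian Harish-Chandra module of a real reductive group, with irreducible associated cycle and very weakly unipotent annihilator, is unitary.
\end{theorem}

These results fall short of the main open problems in the subject. We prove Conjecture \ref{conj:DM} only for unipotent representations, and we have no analogue of Theorem \ref{thm:introrigid} for real groups. We also do not settle the conjecture of \cite{LMBM} that the canonical quantization of an arbitrary conical symplectic singularity is simple; our method depends on the Casimir element.

\section{Bimodules and nilpotent covers}

In this section, we fix notation and state the results that will be used. References to \cite{LMBM} follow the numbering used in \cite{MBM}.

\subsection{Harish-Chandra bimodules}

Fix a Cartan subalgebra $\fh$ and an invariant bilinear form which is positive definite on $\fh^*_\RR$. For $\gamma \in \fh^*$, write $J(\gamma)$ for the unique maximal ideal with infinitesimal character $\gamma$.

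By a \emph{bimodule} we mean a Harish-Chandra bimodule of finite length whose adjoint action integrates to $G$. This is the same as a Harish-Chandra module for $G$ regarded as a real group. The associated variety $V(\cB)$ of a bimodule agrees with those of its left and right annihilators. An irreducible bimodule with a nonzero $G$-invariant vector is of the form $U(\fg)/J(\gamma)$.

Suppose $V(\cB) \subset \bO$, and let $e \in \OO$. The isotropy representation of $\gr \cB$ defines an effective class $[\cB]_\OO$ in the Grothendieck group of $G_e$, additive in $\cB$, see \cite{Vogan1991}. We say that $\cB$ is \emph{small} if $[\cB]_\OO=0$, that is, if $V(\cB) \neq \bO$.

\begin{lemma}\label{lem:big}
Suppose $V(J(\gamma)) = \bO$. Let $\cB$ be a bimodule with left infinitesimal character $\gamma$ and $V(\cB) \subset \bO$. Then every composition factor of $\cB$ has left annihilator $J(\gamma)$. If $[\cB]_\OO$ is an irreducible representation, then $\cB$ is irreducible. The same holds on the right.
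\end{lemma}

\begin{proof}
The left annihilator $I$ of a composition factor is primitive and contained in $J(\gamma)$, and $V(I) \subset \bO$. A proper inclusion of prime ideals lowers the dimension of the associated variety \cite{BK}, so $I = J(\gamma)$. Hence every composition factor contributes to $[\cB]_\OO$.
\end{proof}

\begin{definition}
An ideal $J$ with real infinitesimal character $\gamma$ is \emph{weakly unipotent} if, for each module $M$ annihilated by $J$ and each finite-dimensional representation $F$ of the adjoint group, all infinitesimal characters occurring in $F \otimes M$ have length at least $|\gamma|$.
\end{definition}

It is enough to test this on $M = U(\fg)/J$.

\subsection{Parabolic induction}

Let $P = LN$ be a parabolic subgroup, and put $\fX(\fl) = (\fl/[\fl,\fl])^* \subset \fh^*$. If $\lambda,\mu \in \fX(\fl)$ and $\lambda - \mu$ is a character of $L$, let $\CC_{\lambda,\mu}$ be the one-dimensional bimodule with left action $\lambda$ and right action $\mu$. For real $\lambda$, the character $\CC_{\lambda,-\lambda}$ is unitary and $\CC_{\lambda,\lambda}$ is positive.

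Normalized induction $\Ind = \Ind_L^G$ from $P$ has the following standard properties, see \cite{Knapp}.

\begin{itemize}
\item[(I1)] It is exact and faithful. It preserves unitarity and infinitesimal characters, and commutes with contragredient and Hermitian duals. The composition factors of $\Ind \cB$ depend only on the $G$-conjugacy class of $(L,\cB)$.
\item[(I2)] Let $F$ be a finite-dimensional representation of $G$, acting on the left. Then $F \otimes \Ind \cB$ is filtered by bimodules $\Ind(F_i \otimes \cB)$, where $F|_L = \bigoplus F_i$.
\item[(I3)] A nonzero map $\cB' \to \Ind\cB$ gives a nonzero map of left $\fp$-modules $\cB' \to \cB \otimes \CC_{\rho(\fn)}$, where $\fn$ acts trivially on the target.
\end{itemize}

Let $\tO_L$ be an equivariant cover of a nilpotent $L$-orbit $\OO_L$, and put
$$Y^\circ = G \times^P (\tO_L \times \fp^\perp).$$
The open $G$-orbit $\tO \subset Y^\circ$ covers the induced orbit $\OO$. It is said to be \emph{birationally induced} from $(L,\tO_L)$. Fix $x \in \tO_L$. A representation $\sigma_L$ of $L_x$ defines an equivariant vector bundle on $\tO_L$, and by pullback one on $Y^\circ$.

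\begin{itemize}
\item[(I4)] Suppose $V(\cB) \subset \bO_L$ and $[\cB]_{\OO_L}$ is the direct image of the bundle defined by $\sigma_L$. Then $V(\Ind\cB) \subset \bO$, and $[\Ind \cB]_\OO$ is the direct image of the corresponding bundle on $\tO \subset Y^\circ$.
\end{itemize}

Indeed, $\Ind \cB$ has the same $G$-character as the derived direct image of $\gr\cB$ from $G \times^P(\bO_L \times \fp^\perp)$. A class in the equivariant $K$-theory of the nilpotent cone is determined by its character \cite{AV}.

\subsection{Quantizations of nilpotent covers}\label{subsec:covers}

Assume $G$ is semisimple. Let $\tO$ be a nilpotent cover and $X = \Spec \CC[\tO]$. The cover is \emph{birationally rigid} if it is not birationally induced from a proper Levi subgroup. Up to conjugacy, there is a unique pair $(L,\tO_L)$, with $\tO_L$ birationally rigid, from which $\tO$ is birationally induced. We call it the \emph{minimal datum} of $\tO$. If $\tO$ is an orbit, so is $\tO_L$. The variety
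$$Y = G \times^P(\Spec\CC[\tO_L] \times \fp^\perp)$$
is a $\mathbb{Q}$-factorial terminalization of $X$.

Let $\fL_k$ be the codimension 2 leaves of $X$. The slice to $\fL_k$ is a Kleinian singularity $\CC^2/\Gamma_k$, and its minimal resolution $\fS_k$ embeds in $Y^{\mathrm{reg}}$. We identify $H^2(\fS_k,\ZZ)$ with the weight lattice $\Lambda_k$ of the corresponding simply laced root system, so that the exceptional curves are the negatives of the simple roots. Let $W_k$ be the Weyl group. The group $\pi_k = \pi_1(\fL_k)$ acts by diagram automorphisms. Put
$$\epsilon_k = |\Gamma_k|^{-1} \sum_i a_i \varpi_i,$$
where the $\varpi_i$ are the fundamental weights and the $a_i$ are the coefficients of the highest root.

The following facts are recalled in \cite[Secs 2, 3 and 4.1]{MBM}.

\begin{itemize}
\item[(Q1)] $\tO$ is birationally rigid if and only if $H^2(\tO,\CC)=0$ and $X$ has no codimension 2 leaves.
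\item[(Q2)] Pullback from $G/P$ and restriction give isomorphisms
$$\eta: \fX(\fl) \xrightarrow{\sim} H^2(Y^{\mathrm{reg}},\CC) \xrightarrow{\sim} H^2(\tO,\CC) \oplus \bigoplus_k (\Lambda_k \otimes \CC)^{\pi_k}.$$
Thus $W^X = \prod_k W_k^{\pi_k}$ acts on $\fX(\fl)$. If $\tO$ is an orbit, this action is induced by elements of $N_G(L)$ which preserve $\OO_L$ \cite[Prop 4.7]{Losev}.
\item[(Q3)] The Hamiltonian quantizations of $\CC[\tO]$ are the fibers $\cA_\lambda(\tO)$ of a $G$-algebra $\cA$ over $\CC[\fX(\fl)]$, whose isotypic components are free of finite rank. We have $\cA_{w\lambda} \simeq \cA_\lambda$ for $w \in W^X$ \cite[Sec 3]{Losev}. Write $\gamma_0(\tO)$ for the infinitesimal character of $\cA_0(\tO)$. Then $\cA_\lambda(\tO)$ has infinitesimal character $\gamma_0(\tO_L)+\lambda$ \cite[Prop 8.1.1]{LMBM}.
\item[(Q4)] Suppose $\hO \to \tO$ is Galois and $\hO$ is birationally rigid. Let $\delta = \eta^{-1}(0,(\epsilon_k)_k)$. Then $\gamma_0(\hO) = \gamma_0(\tO_L) + \delta$ \cite[Props 5.3.1, 8.1.3]{LMBM}.
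\end{itemize}

\subsection{Unipotent ideals}

Let $I_\lambda(\tO)$ be the kernel of $U(\fg) \to \cA_\lambda(\tO)$. The unipotent ideals $I_0(\tO)$ have the following properties.

\begin{itemize}
\item[(U1)] $I_0(\tO)$ is maximal, with associated variety $\bO$ \cite[Sec 5]{MBM}.
\item[(U2)] $I_0(\tO)$ is weakly unipotent \cite{MY}.
\item[(U3)] Among the covers with a given unipotent ideal there is a largest one, and it is Galois over $\OO$. The map $\cB \mapsto [\cB]_\OO$ is a bijection from the unipotent representations with this annihilator to the irreducible representations of the Galois group. If $\Spec\CC[\tO]$ has no codimension 2 leaves, the largest cover with ideal $I_0(\tO)$ is the universal equivariant cover \cite[Secs 6.5, 6.6]{LMBM}.
\item[(U4)] Unipotent representations are unitary \cite[Thm 1.1]{DM}.
\end{itemize}

\section{Maximality of quantized ideals}\label{sec:max}

In this section $G$ is semisimple and $\OO$ is a nilpotent orbit with minimal datum $(L,\OO_L)$. Write $I_L = I_0(\OO_L)$ and $\gamma_L = \gamma_0(\OO_L)$. Note that $\gamma_L$ is real and orthogonal to $\fX(\fl)$. Define
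$$\Omega(\OO) = \{\lambda \in \fX(\fl)_\RR \mid J(\gamma_L+\lambda) \text{ is weakly unipotent, with associated variety } \bO\}.$$

\begin{theorem}\label{thm:convex}
The set $\Omega(\OO)$ is convex. If $\operatorname{Re}\lambda \in \Omega(\OO)$, then $\cA_\lambda(\OO)$ is an irreducible bimodule. In particular $I_\lambda(\OO) = J(\gamma_L+\lambda)$, this ideal has associated variety $\bO$, and $\cA_\lambda(\OO) = U(\fg)/I_\lambda(\OO)$ is simple.
\end{theorem}

This contains Theorem \ref{thm:introconvex}. By (U3), a unipotent ideal attached to a cover of $\OO$ comes from a Galois cover $\tO$. The Galois invariants in $\cA_0(\tO)$ form a quantization $\cA_\lambda(\OO)$, and $\lambda \in \Omega(\OO)$ by (U1) and (U2).

\subsection{A Casimir argument}

Consider the bimodules
$$N(\lambda) = \Ind\big((U(\fl)/I_L) \otimes \CC_{\lambda,\lambda}\big), \qquad \lambda \in \fX(\fl).$$
The quotient $U(\fl)/I_L$ is a nonzero sub-bimodule of $\cA_0(\OO_L)$, so its isotropy representation is trivial of dimension one. Since the induction is birational, (I4) shows that the same is true of $N(\lambda)$. Thus $N(\lambda)$ has exactly one composition factor which is not small.

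Let $\Sigma$ be the set of infinitesimal characters of $\fl$ which occur in the left modules $F \otimes U(\fl)/I_L$, as $F$ runs over the finite-dimensional representations of the adjoint group of $G$. It is a countable set of real weights. For $\xi \in \Sigma$, let $\xi^{\fz}$ be the orthogonal projection of $\xi$ to $\fX(\fl)$, and put
$$q_\xi(\lambda) = (\xi+\lambda,\xi+\lambda) - (\gamma_L+\lambda,\gamma_L+\lambda) = |\xi|^2-|\gamma_L|^2 + 2(\xi^{\fz},\lambda).$$
This is an \emph{affine} function of $\lambda$, with real coefficients. It is nonconstant exactly when $\xi$ lies in $\Sigma' = \{\xi \in \Sigma \mid \xi^{\fz} \neq 0\}$.

\begin{lemma}\label{lem:casimir}
If $q_\xi(\lambda) \neq 0$ for all $\xi \in \Sigma'$, then $N(\lambda)$ is irreducible and $V(J(\gamma_L+\lambda)) = \bO$.
\end{lemma}

\begin{proof}
Consider the following condition on a left $\fl$-module $Z$.
\begin{itemize}
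\item[$(*)$] $Z$ is annihilated by a maximal ideal with associated variety $\bO_L$ and infinitesimal character $\gamma$, say. If $F_\beta$ is a $\fz(\fl)$-weight space of nonzero weight in a finite-dimensional representation of the adjoint group, then $(\xi,\xi) \neq (\gamma,\gamma)$ for every infinitesimal character $\xi$ of $F_\beta \otimes Z$.
\end{itemize}
The condition passes to subquotients and to linear duals. By hypothesis and (U1), it holds for $(U(\fl)/I_L) \otimes \CC_{\lambda,\lambda}$.

Let $Z$ satisfy $(*)$, and put $M(Z) = U(\fg) \otimes_{U(\fp)} (Z \otimes \CC_{-\rho(\fn)})$. We claim that every quotient of $M(Z)$ is $M(Z')$ for a quotient $Z'$ of $Z$. The module $M(Z)$ is the sum of its $\fz(\fl)$-weight spaces, which are the $\fl$-modules $S(\fn^-)_\beta \otimes Z \otimes \CC_{-\rho(\fn)}$. It suffices to show that a nonzero submodule meets the top weight space. If it does not, it contains a nonzero $\fn$-invariant vector in a weight space with $\beta \neq 0$. We may take this vector to have an infinitesimal character $\xi - \rho(\fn)$ for $\fl$, where $\xi$ occurs in $S(\fn^-)_\beta \otimes Z$. The Casimir element of $\fg$ acts on it by $(\xi,\xi)-(\rho,\rho)$, and on all of $M(Z)$ by $(\gamma,\gamma)-(\rho,\rho)$. Since $S(\fn^-)_\beta$ is an $\fl$-summand of a weight space in a finite sum of symmetric powers of $\fg$, this contradicts $(*)$.

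Now let $\cB_L$ be a bimodule satisfying $(*)$ on the left, and let $\cB'$ be a nonzero sub-bimodule of $\Ind \cB_L$. Dualizing (I3) gives a nonzero map of $\fg$-modules $M(\cB_L^*) \to (\cB')^*$. Its image is $M(Z')$ with $Z' \neq 0$. The annihilator of $M(Z')$ is induced from that of $Z'$, so its associated variety has dimension $\dim \OO_L + 2\dim \fn = \dim \OO$, see \cite[Kap 15]{Jantzen}. Hence $\cB'$ is not small.

Applying this to $N(\lambda)$ and to its contragredient, we find that $N(\lambda)$ has no nonzero small sub-bimodule or quotient. Only one of its composition factors is not small, so it is irreducible. It has a nonzero $G$-invariant vector by Frobenius reciprocity, and is therefore $U(\fg)/J(\gamma_L+\lambda)$.
\end{proof}

\subsection{The non-maximal locus}

\begin{lemma}\label{lem:hyperplanes}
The following conditions on $\lambda \in \fX(\fl)$ are equivalent:
\begin{itemize}
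\item[(i)] $V(J(\gamma_L+\lambda)) = \bO$.
\item[(ii)] $\cA_\lambda(\OO)$ is an irreducible bimodule.
\end{itemize}
The set where they fail is a union of some of the hyperplanes $\{q_\xi = 0\}$, $\xi \in \Sigma'$.
\end{lemma}

\begin{proof}
Write $\cA_\lambda = \cA_\lambda(\OO)$. Its isotropy representation is trivial of dimension one, so (i) implies (ii) by Lemma \ref{lem:big}. Conversely (ii) implies $\cA_\lambda = U(\fg)/J(\gamma_L+\lambda)$, because $1$ is $G$-invariant.

Let $T: \cA \to \cA^G = \CC[\fX(\fl)]$ be the equivariant projection, and put $\langle a,b\rangle = T(ab)$. For $u \in U(\fg)$ we have
$$\langle au,b\rangle = \langle a,ub\rangle, \qquad \langle ua,b\rangle = \langle a,bu\rangle.$$
We claim that (ii) holds if and only if this form is nondegenerate on $\cA_\lambda$. Its two radicals are sub-bimodules which do not contain $1$, so they vanish under (ii). Suppose conversely that the form is nondegenerate. Since $\gr \cA_\lambda = \CC[\OO]$ is a domain, $\cA_\lambda$ has no nonzero small sub-bimodule. If $\cA_\lambda/\cB$ were a nonzero small quotient, then $\cB^\perp$ would be nonzero. It would be killed on the left by the right annihilator of $\cA_\lambda/\cB$, and hence small. So there is no such quotient, and $\cA_\lambda$ is irreducible as in Lemma \ref{lem:casimir}.

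For an irreducible representation $\tau$ of $G$, the form pairs the $\tau$- and $\tau^*$-isotypic components of $\cA$. By Lemma \ref{lem:casimir}, this pairing is nondegenerate at every $\lambda$ outside the hyperplanes $\{q_\xi=0\}$, $\xi \in \Sigma'$. So the two components have equal rank, and the determinant $D_\tau \in \CC[\fX(\fl)]$ has its zeros in a countable union of hyperplanes. Each irreducible component of the hypersurface $\{D_\tau = 0\}$ is then one of those hyperplanes. The set where (ii) fails is the union of these hypersurfaces.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
Let $\mu \in \Omega(\OO)$. By Lemma \ref{lem:big}, all composition factors of $N(\mu)$ are annihilated on the left by $J(\gamma_L+\mu)$. By (I1) and (I2), the left infinitesimal characters occurring in the bimodules $F \otimes N(\mu)$ are exactly the $\xi + \mu$ with $\xi \in \Sigma$. Weak unipotence therefore gives
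\begin{equation}\label{eq:positive}
q_\xi(\mu) \geq 0 \qquad \text{for all } \xi \in \Sigma, \ \mu \in \Omega(\OO).
\end{equation}

Suppose $\operatorname{Re}\lambda$ is a convex combination, with positive coefficients, of $\mu_1,\dots,\mu_r \in \Omega(\OO)$. If the conditions of Lemma \ref{lem:hyperplanes} fail at $\lambda$, they fail on an entire hyperplane $\{q_\xi=0\}$ through $\lambda$. Taking real parts gives $q_\xi(\operatorname{Re}\lambda)=0$. By (\ref{eq:positive}), $q_\xi(\mu_1)=0$. So the conditions fail at $\mu_1$, contradicting $\mu_1 \in \Omega(\OO)$. This proves that they hold at $\lambda$.

If $\lambda$ is moreover real, then $N(\lambda) = U(\fg)/J(\gamma_L+\lambda)$ by Lemma \ref{lem:big}. Also $q_\xi(\lambda) \geq 0$ for all $\xi \in \Sigma$, by (\ref{eq:positive}). Hence $J(\gamma_L+\lambda)$ is weakly unipotent, and $\lambda \in \Omega(\OO)$.
\end{proof}

\section{Reduction to rigid orbits}

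\begin{definition}\label{def:essential}
Let $G_1,\dots,G_s$ be the simply connected simple factors of $G$. An irreducible bimodule is \emph{essentially unipotent} if its pullback to $Z(G)^\circ \times \prod G_i$ is the tensor product of a unitary character and unipotent representations of the $G_i$.
\end{definition}

Unipotent representations are essentially unipotent. Indeed, each codimension 2 leaf of a product comes from a single factor, so the largest cover in (U3) is a product; compare \cite[Sec 5]{MBM}.

\begin{theorem}\label{thm:step}
Let $\cB$ be an essentially unipotent representation of $G$ with $V(\cB) = \bO$, where $\OO$ is not rigid. There is a proper Levi subgroup $L$ and an essentially unipotent representation $\cB_L$ of $L$ such that one of the following holds:
\begin{itemize}
\item[(a)] $\cB$ is a direct summand of $\Ind\cB_L$.
\item[(b)] For some $\nu \in \fX(\fl)_\RR$, the bimodules $\Ind(\cB_L \otimes \CC_{t\nu/2,t\nu/2})$, $0 \leq t \leq 1$, are irreducible and unitary, and the one at $t=1$ is $\cB$.
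\end{itemize}
\end{theorem}

Since the semisimple rank drops at each step, we obtain the following.

\begin{cor}\label{cor:rigid}
For every unipotent representation $\cB$ of $G$, there are Levi subgroups $L_0 \subset \dots \subset L_r = G$ and essentially unipotent representations $\cB_i$ of $L_i$ with the following properties: $\cB_0$ is attached to a rigid orbit, $\cB_r = \cB$, and $\cB_{i+1}$ is obtained from $\cB_i$ by (a) or (b).
\end{cor}

\subsection{Inertia groups}

Until Section \ref{subsec:proof}, let $G$ be simple and simply connected. Let $\OO$ be an orbit whose universal cover $\hO$ is birationally rigid, and let $\Gamma = \pi_1(\OO)$. For a subgroup $H \subset \Gamma$, put $\OO' = \hO/H$, and apply the notation of Section \ref{subsec:covers} to $\OO'$.

By (Q1), $\Spec\CC[\hO]$ is smooth over the general point of each codimension 2 leaf $\fL_k$ of $X = \Spec\CC[\OO']$. The stabilizer in $H$ of a point above it is therefore a copy of $\Gamma_k$. We call these stabilizers the \emph{inertia groups} of $\OO'$. Note also that $H^2(\OO',\CC) = H^2(\hO,\CC)^H = 0$.

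\begin{lemma}\label{lem:scalar}
Let $\sigma$ be an irreducible representation of $\Gamma$. Suppose $\sigma$ is trivial on every involution contained in an inertia group of $\OO$. Then every inertia group of $\OO$ acts in $\sigma$ by scalars.
\end{lemma}

\begin{proof}
This is clear if all inertia groups have order 2, or if $\Gamma$ is abelian. The latter holds in types $A$ and $C$ \cite[Cor 6.1.6]{CM}.

For spin groups, $\Gamma$ has a central subgroup $C$ of order at most 2 such that $\Gamma/C$ is an elementary abelian 2-group (loc.\ cit.). A subgroup of $\mathrm{SL}(2)$ has at most one involution. So an inertia group of order greater than 2 contains an element of order 4, whose square generates $C$. Then $\sigma$ is trivial on $C$, and is one-dimensional.

In exceptional types, all inertia groups have order 2 except for four orbits, see \cite[Prop 7.6.16]{LMBM} or \cite[Sec 3.9]{MBM}. For $2A_2$, $A_5$ and $E_6(a_3)$ in $E_6$, the group $\Gamma$ is abelian. For $E_8(b_6)$, we have $\Gamma = S_3$ and one of the leaves is of type $A_1$. So $\sigma$ is trivial on a transposition, and hence trivial.
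\end{proof}

Each coset of the root lattice in $\Lambda_k$ contains a unique dominant weight which is zero or minuscule.

\begin{lemma}\label{lem:alcove}
Let $\omega_k \in \Lambda_k$ be dominant and either zero or minuscule. Let $w_k$ be the longest element of its stabilizer in $W_k$. Then $w_k \epsilon_k = \omega_k - \epsilon_k$.
\end{lemma}

\begin{proof}
Put $a_0=1$, so that $\sum_{i \geq 0} a_i^2 = |\Gamma_k|$. Then $\epsilon_k$ is the point of the fundamental alcove at which the $i$th affine simple root takes the value $a_i/|\Gamma_k|$, for all $i \geq 0$. It is therefore fixed by every symmetry of the alcove. Let $w_0$ be the longest element of $W_k$. Both $-w_0$ and $y \mapsto \omega_k + w_kw_0y$ are such symmetries \cite[Chp VI, Sec 2.3]{Bourbaki}. Thus $\epsilon_k = \omega_k + w_kw_0\epsilon_k = \omega_k - w_k\epsilon_k$.
\end{proof}

\subsection{Induced realizations}

Let $(L,\OO'_L)$ be the minimal datum of $\OO'$. Put $\gamma_L = \gamma_0(\OO'_L)$, and let $\delta$ be as in (Q4).

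\begin{prop}\label{prop:realize}
Let $\sigma$ be an irreducible representation of $H$ in which every inertia group of $\OO'$ acts by scalars. There are $\omega \in \fX(\fl)_\RR$ and a bimodule $\cB_L$ with the following properties:
\begin{itemize}
\item[(i)] Each component $\omega_k$ of $\eta(\omega)$ is dominant and either zero or minuscule. It is zero if and only if $\Gamma_k$ acts trivially in $\sigma$.
\item[(ii)] $\cB_L$ is a direct sum of essentially unipotent representations with infinitesimal characters $(\gamma_L+\omega/2,\gamma_L-\omega/2)$. If $H = \Gamma$, it is irreducible.
\item[(iii)] Put $\nu = 2\delta-\omega$ and $N = \Ind(\cB_L \otimes \CC_{\nu/2,\nu/2})$. The composition factors of $N$ are unipotent with annihilator $I_0(\hO)$, and $[N]_\OO = \Ind_H^\Gamma \sigma$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: extending the bundle.} Let $\cV$ be the equivariant flat bundle on $\OO'$ defined by $\sigma$. The prime divisors $D$ in $Y^\circ \setminus \OO'$ are the exceptional divisors of $Y \to X$. Each lies over a leaf $\fL_k$ and cuts out a $\pi_k$-orbit of exceptional curves on $\fS_k$. A small loop around $D$ belongs to an inertia group, so its monodromy is a scalar $\exp(2\pi i a_D)$. The rational numbers $a_D$ may be changed by arbitrary integers.

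The loops around the exceptional curves generate the abelianization of $\Gamma_k$, with relations given by the intersection matrix. Hence $\sum a_D[D]$ restricts on $\fS_k$ to a $\pi_k$-invariant element of $\Lambda_k$. This element lies in the root lattice if and only if $\Gamma_k$ acts trivially. By changing the $a_D$ we can replace it with any $\pi_k$-invariant element of the same coset. In particular, we can make either it or its negative dominant and zero or minuscule.

Let $f_D$ be local equations for the divisors. Extend $\cV$ to $Y^\circ$ by taking as local generators the sections $s\prod f_D^{-a_D}$, where $s$ is a multivalued flat section. After this twist the connection has no monodromy or poles in codimension one, and $Y^\circ$ is smooth. So the extension $\widetilde{\cV}$ is a vector bundle. It is algebraic because the monodromy is finite, and it is $G$-equivariant.

\emph{Step 2: restricting to the zero section.} The variety $Y^\circ$ is a vector bundle over $G/P_x$, where $x \in \OO'_L$ and $P_x = L_xN$. Let $\sigma_L$ be the representation of $P_x$ on the fiber of $\widetilde{\cV}$ at the base point. By homotopy invariance of equivariant $K$-theory, $\widetilde{\cV}$ has the same class as the pullback of $\sigma_L$. Restricting to $\OO'$, we see that $\sigma_L$ gives the class $[\sigma]$. So $\sigma_L$ is irreducible, and it factors through $L_x$.

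The Lie algebra $\fg$ acts on $\cV$ through the flat connection. It follows from the form of the local generators that $\mathrm{Lie}(P_x)$ acts in $\sigma_L$ by scalars, just as it acts on the fiber of the $\mathbb{Q}$-line bundle $\mathcal{O}(\sum a_DD)$. Since $G$ is semisimple, equivariant line bundles on $Y^\circ$ are determined up to torsion by their rational Chern classes. Also $H^2(Y^\circ,\CC) = H^2(Y^{\mathrm{reg}},\CC)$, as the complement has codimension at least 2. By (Q2), $\fl_x$ therefore acts by the restriction of a rational $\omega \in \fX(\fl)$ with $\eta(\omega) = \pm\sum a_D[D]$. The sign depends only on conventions, and by Step 1 we can choose the $a_D$ so that (i) holds.

\emph{Step 3: the inducing bimodule.} Let $L^{\mathrm{sc}}$ be the simply connected cover of the derived group of $L$. On $Z(L)^\circ \times L^{\mathrm{sc}}$, the weight $\omega$ integrates to a character, because $Z(L)^\circ$ acts in $\sigma_L$ through it. The twist $\sigma_L \otimes \omega^{-1}$ is a representation of $\pi_1(\OO'_L)$. Induce it to the fundamental group of the orbit below $\OO'_L$. Since $\OO'_L$ is birationally rigid, (Q1) and (U3) show that the result is the isotropy representation of a direct sum $\cB^0$ of unipotent representations of $L^{\mathrm{sc}}$ with annihilator $I_0(\OO'_L)$.

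Put $\cB_L = \cB^0 \otimes \CC_{\omega/2,-\omega/2}$. Its isotropy representation is the direct image of $\sigma_L$. The kernel of $Z(L)^\circ \times L^{\mathrm{sc}} \to L$ acts trivially on that representation, and so on $\cB_L$. If $H = \Gamma$, then $\OO'_L$ is an orbit and $\cB_L$ is irreducible. This proves (ii).

\emph{Step 4.} By (I4) and Step 2, $[N]_\OO = \Ind_H^\Gamma\sigma$. The infinitesimal characters of $N$ are $\gamma_L+\delta$ and $\gamma_L+\delta-\omega$. The elements $w_k$ of Lemma \ref{lem:alcove} are $\pi_k$-invariant, so they define $w \in W^X$ with
\begin{equation}\label{eq:w}
w\omega = \omega, \qquad w\delta = \omega-\delta, \qquad w\nu = -\nu.
\end{equation}
Since $-\delta \in W^X\delta$, we get $\delta - \omega \in W^X\delta$. By (Q3) and (Q4), both infinitesimal characters of $N$ are conjugate to $\gamma_0(\hO)$. Now (iii) follows from (U1) and Lemma \ref{lem:big}.
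\end{proof}

\subsection{Proof of Theorem \ref{thm:step}}\label{subsec:proof}

We may pass to $Z(G)^\circ \times \prod G_i$. The kernel of the covering acts on an induced bimodule as it acts on the inducing one, so the data we construct will descend. Some factor of $\OO$ is not rigid, and we can leave the other factors unchanged. So assume that $G$ is simple and simply connected.

Let $\tO$ be the largest cover whose unipotent ideal annihilates $\cB$. Let $\Gamma$ be its Galois group and $\sigma = [\cB]_\OO$.

\vspace{2mm}
\noindent\emph{Case 1: $\tO$ is not birationally rigid.} Let $(L,\tO_L)$ be its minimal datum, so that $L \neq G$. By (Q3), (U1) and Lemma \ref{lem:big}, the composition factors of $\cA_0(\tO_L)$ are unipotent, and those of $\Ind\cA_0(\tO_L)$ are unipotent with annihilator $I_0(\tO)$. By (I4), the isotropy class of the latter bimodule is the regular representation of $\Gamma$. By (U3), $\cB$ occurs in $\Ind\cB_L$ for some composition factor $\cB_L$ of $\cA_0(\tO_L)$. This induced bimodule is unitary by (U4), so (a) holds.

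\vspace{2mm}
From now on $\tO$ is birationally rigid. By (U3), it is the universal cover $\hO$. We claim that $\Spec\CC[\OO]$ has a codimension 2 leaf. Otherwise no cover of $\OO$ would have one. Every cover also has $H^2=0$, so all covers would be birationally rigid by (Q1). This is impossible, since $\OO$ is induced from a proper Levi subgroup.

\vspace{2mm}
\noindent\emph{Case 2: $\sigma(s) \neq 1$ for an involution $s$ in an inertia group of $\OO$.} Let $H = \{1,s\}$. The element $s$ fixes a codimension 2 subvariety, so $\OO' = \hO/H$ has at least one inertia group and $L \neq G$. All its inertia groups equal $H$, and all its leaves of codimension 2 are of type $A_1$.

Apply Proposition \ref{prop:realize} to the sign character of $H$. Each $\omega_k$ is the fundamental weight and $\epsilon_k = \omega_k/2$. Thus $\nu=0$, and $N = \Ind\cB_L$ is unitary. By Frobenius reciprocity, $\sigma$ occurs in $[N]_\OO = \Ind_H^\Gamma \mathrm{sgn}$. So $\cB$ is a direct summand of $N$. Replacing $\cB_L$ by one of its irreducible summands gives (a).

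\vspace{2mm}
\noindent\emph{Case 3: $\sigma$ is trivial on all such involutions.} By Lemma \ref{lem:scalar}, Proposition \ref{prop:realize} applies to $H = \Gamma$ and $\sigma$. Here $(L,\OO_L)$ is the minimal datum of $\OO$, and $L \neq G$ by the claim. Put
$$N_t = \Ind(\cB_L \otimes \CC_{t\nu/2,t\nu/2}), \qquad -1 \leq t \leq 1.$$
Then $[N_t]_\OO = \sigma$ for all $t$, and $N_1 = \cB$ by (U3).

We first show that $N_t$ is irreducible. Its left infinitesimal character is $\gamma_L+\lambda_t$, where $\lambda_t = (\omega+t\nu)/2$. By (\ref{eq:w}), $\lambda_1 = \delta$ and $\lambda_{-1} = w\delta$. Both points lie in $\Omega(\OO)$, by (Q3), (Q4), (U1) and (U2). Theorem \ref{thm:convex} now gives $\lambda_t \in \Omega(\OO)$, and Lemma \ref{lem:big} shows that $N_t$ is irreducible.

Next we show that $N_t$ is Hermitian. By (Q2), $w$ is represented by an element of $N_G(L)$ which preserves $\OO_L$. So $w\cB_L$ is essentially unipotent with the same annihilators as $\cB_L$. Let $\sigma_L$ and $\sigma_L'$ be the isotropy representations of $\cB_L$ and $w\cB_L$. Since $w\omega = \omega$, the Lie algebra $\fl_x$ acts in both by $\omega$. By (I1) and (I4), both pull back to $\sigma$ under the homomorphism $G_e \to L_x$, where $e$ is a general point of $\{x\} \times \fp^\perp$. The $P_x$-orbit of $e$ is open in this affine space, hence connected. So the image of $G_e$ meets every component of $L_x$. It follows that $\sigma_L \simeq \sigma'_L$, and that $w\cB_L \simeq \cB_L$ by (U3).

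Since $w\nu = -\nu$, we conclude from (I1) that $N_t \simeq N_{-t}$. As $\cB_L$ is unitary, $N_{-t}$ is the Hermitian dual of $N_t$. Thus $N_t$ is Hermitian.

The invariant form on $N_t$ is given by an intertwining operator. After normalization, it is nonzero and depends continuously on $t$, see \cite[Chp XVI]{Knapp}. It is nondegenerate because $N_t$ is irreducible, so its signature on each isotypic component is constant. It is definite at $t=0$, and hence for all $t$. This proves (b). \qed

\begin{rmk}
The proof applies (U4) only to proper Levi subgroups, and it shows that $\cB$ is unitary. By induction on the rank, the unitarity of all unipotent representations therefore follows from the case of rigid orbits, together with (U1)--(U3).
\end{rmk}

\begin{example}
Let $\OO = G_2(a_1)$, so that $\Gamma = S_3$ and the inertia groups are generated by transpositions. The sign and reflection representations fall under Case 2. The corresponding bimodules are the two summands of a single unitarily induced representation. The trivial representation falls under Case 3, with $\omega=0$. By \cite[Sec 4.3]{MBM}, $L$ has simple root $\alpha_2$, the bimodule $\cB_L$ is trivial, and $\delta$ is half the first fundamental weight.
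\end{example}

\section{Real groups}\label{sec:real}

Let $G_\RR$ be a real reductive group in the sense of \cite{DM}; it need not be linear. Let $M$ be an irreducible $(\fg,K)$-module with real infinitesimal character. Write $M = \Gamma(\cM)$, where $\cM$ is the irreducible equivariant twisted Hodge module on the flag variety at the dominant parameter $\lambda$. Let $\gr M$ be the associated graded module for the Hodge filtration, and $\DD\cM$ the dual Hodge module. We use the following results.

\begin{itemize}
\item[(H1)] $R\Gamma(\gr \cM) = \gr M$ \cite[Thm 1.3]{DV}.
\item[(H2)] If $M$ is Hermitian, the Cartan involution $\theta$ acts on $M$ and preserves the Hodge filtration. Then $M$ is unitary if and only if $\pm\theta$ acts on $\gr_p M$ by $(-1)^p$ for all $p$ \cite[Thm 1.8]{DV}.
\item[(H3)] If the annihilator of $M$ is very weakly unipotent, then $H^i(\gr \DD\cM) = \gr H^i(\DD\cM)$ for all $i$. This is \cite[Thm 1.10]{DM}, applied to $\DD\cM$ as in the proof of \cite[Thm 1.8]{DM}.
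\end{itemize}

Very weak unipotence is the condition introduced in \cite{DM}; it is implied by weak unipotence. Davis and Mason-Brown combine (H3) with maximality to show that $\gr M$ is Cohen--Macaulay. We follow their argument, but observe that a weaker conclusion holds without maximality and suffices for unitarity.

The associated cycle of $M$ is \emph{irreducible} if it consists of one $K$-orbit with an irreducible isotropy representation. Write $\Dim$ for Gelfand--Kirillov dimension.

\begin{theorem}\label{thm:real}
Suppose the annihilator of $M$ is very weakly unipotent.
\begin{itemize}
\item[(i)] Every nonzero $S(\fg)$-submodule of $\gr M$ has support of dimension $\Dim M$.
\item[(ii)] If $M$ is Hermitian and has irreducible associated cycle, then $M$ is unitary.
\end{itemize}
\end{theorem}

\begin{proof}
Write $U = U(\fg)$, $S = S(\fg)$ and $n = \dim \fg$. Let $c$ be the dimension of a Borel subalgebra. The Serre dual of $\gr\cM$ is $\gr\DD\cM$, up to a shift, by a theorem of Saito (see \cite[Sec 1.4]{DM}). Grothendieck duality for the Springer map and (H1) give
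$$\Ext^i_S(\gr M,S) \simeq H^{i-c}(\gr\DD\cM), \qquad \Ext^i_U(M,U) \simeq H^{i-c}(\DD\cM),$$
where right modules are converted to left modules by the principal anti-automorphism. The second isomorphism is the filtered form of the first. To see this, note that the natural map from $R\Hom(\cM,\mathcal{D}_\lambda)$ to $R\Hom_{U_\lambda}(M,U_\lambda)$ induces the duality isomorphism on associated graded complexes, and that $U_\lambda = \Gamma(\mathcal{D}_\lambda)$ is the quotient of $U$ by a central regular sequence. By (H3), we obtain
\begin{equation}\label{eq:ext}
\dim \operatorname{Supp} \Ext^i_S(\gr M,S) = \Dim \Ext^i_U(M,U) \qquad \text{for all } i.
\end{equation}

As a $U$-module, $M$ is a finite sum of simple modules of the same dimension. It is therefore pure, of grade $j = n - \Dim M$. The algebra $U$ is Auslander regular and Cohen--Macaulay. By the homological criterion for purity \cite{Bjork}, $\Dim\Ext^i_U(M,U) < n-i$ for all $i>j$.

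An associated prime of $\gr M$ of height $i$ lies in the support of $\Ext^i_S(\gr M,S)$. By (\ref{eq:ext}), there is no such prime with $i>j$. This proves (i).

For (ii), let $\varsigma$ act on $\gr_pM$ by $(-1)^p\theta$. The Lie algebra of $K$ acts by zero on $\gr M$. The $(-1)$-eigenspace of $\theta$ in $\fg$ anticommutes with $\theta$ and raises $p$ by one. So $\varsigma$ is an involution of the $(S,K)$-module $\gr M$. If both its eigenspaces were nonzero, both would have support of dimension $\Dim M$ by (i). The associated cycle would then be a sum of two nonzero cycles. Hence $\varsigma = \pm 1$, and $M$ is unitary by (H2).
\end{proof}

\begin{cor}
Let $\fg$ be semisimple and $\lambda \in \Omega(\OO)$. For every real reductive group with complexified Lie algebra $\fg$, each irreducible Hermitian Harish-Chandra module which is annihilated by $I_\lambda(\OO)$ and has irreducible associated cycle is unitary.
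\end{cor}

\begin{proof}
By Theorem \ref{thm:convex}, $I_\lambda(\OO)$ is maximal and weakly unipotent. So it is the annihilator of the module, and Theorem \ref{thm:real} applies.
\end{proof}

\end{document}
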